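\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\E{\mathbb E}
\def\HH{\mathbb H}\def\I{\mathbb I}\def\ep{\epsilon}\def\vp{\varphi}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\tr{\operatorname{tr}}
\def\be{\begin{equation}}\def\ee{\end{equation}}

\title{On the long-time statistics of the periodic focusing\\ nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent
The long-time distribution of solutions of the focusing nonlinear Schr\"odinger equation on the circle is obtained from the spectral theory of the Zakharov--Shabat operator.
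(i) The characteristic function of the field on an isospectral torus is shown to be a Fredholm determinant.
(ii) For every smooth datum perturbed by weak noise, the infinite-time statistics are proved to converge in the semiclassical limit, and the limiting law is identified.
(iii) For a plane wave this law is complex Gaussian. This proves, for infinite-time averages on a long circle, the Rayleigh law of modulational instability found numerically by Agafontsev and Zakharov.
(iv) For all such data the kurtosis doubles.
An example shows that a recently proposed formula for the limiting law is not exact.
\end{abstract}

\section{Introduction}

This paper concerns the values taken over long times by solutions of the focusing nonlinear Schr\"odinger (NLS) equation
\be
i\ep\,\partial_t\psi+\ep^2\partial_x^2\psi+2|\psi|^2\psi=0,\qquad \psi(x+L,t)=\psi(x,t).
\label{e:nls}
\ee
In the variables $x/\ep$ and $t/\ep$ the parameter disappears and the period becomes $\ell=L/\ep$. The semiclassical limit $\ep\downarrow0$ is therefore also the limit of a long circle. Equation \eqref{e:nls} preserves the spectrum of the Zakharov--Shabat (ZS) problem \cite{ZS}
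\be
\ep v'=(-iz\sigma_3+Q)v,\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad
Q=\begin{pmatrix}0&\psi\\-\bar\psi&0\end{pmatrix}.
\label{e:zs}
\ee

The motivation comes from integrable turbulence \cite{Z}. The plane wave $\psi(x,0)=A$ is modulationally unstable, and weak noise turns it into an irregular field. Agafontsev and Zakharov \cite{AZ} found numerically that this field settles into a state with
\be
\operatorname{Prob}\{|\psi|^2>I\}=e^{-I/A^2},
\label{e:rayleigh}
\ee
and they asked for a theoretical explanation. The Rayleigh law \eqref{e:rayleigh} is what a sum of independent linear waves would produce. The state is far from linear, however, since its potential energy is twice its kinetic energy in size. Gelash et al.\ \cite{G+} reproduced \eqref{e:rayleigh} numerically with a dense gas of bound solitons, now called a soliton condensate \cite{ET}. We know of no proof.

The same question arises for any periodic datum $q(x)$. Biondini, Oregero and Tovbis \cite{BOT} proved that the spectrum of \eqref{e:zs} collapses onto the real and imaginary axes as $\ep\downarrow0$, which points to a gas of bound solitons. The averaged densities and fluxes of such gases were studied by Tovbis and Wang \cite{TW}. Assuming that the solution resolves into a soliton gas, Congy et al.\ \cite{C+} derived that the fourth moment doubles. Congy and El \cite{CE} then combined \eqref{e:rayleigh}, taken from the numerics, with an ansatz that is linear in the density of states. Extending a heuristic of \cite{ARS}, they arrived at a mixture of Rayleigh laws with moments
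\be
\E|\psi|^{2n}=n!\,\langle|q|^{2n}\rangle ,
\label{e:mixture}
\ee
where $\langle\cdot\rangle$ is the mean over a period. For the defocusing equation, a formula for the intensity distribution has been derived by physical arguments from the quantum Bose gas \cite{D+}. The limit theorems of \cite{GGMN} treat a different regime, in which a random multi-soliton solution fluctuates about a deterministic one.

Here we determine the limiting law for every smooth $q$, starting from \eqref{e:nls} and with no assumption of random phases or of resolution into a gas. The law is \eqref{e:rayleigh} when $|q|\equiv A$. Formula \eqref{e:mixture} is correct for $n=1,2$, but in general not for $n=3$. Throughout, the infinite-time average is taken before $\ep\downarrow0$. We do not estimate the relaxation time, and we do not treat the opposite order of limits, which is the one that the simulations in \cite{AZ} were designed to approach.

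Section~\ref{s:prelim} collects known facts. Section~\ref{s:torus} gives the exact statistics at fixed period, and Section~\ref{s:semi} contains the main results, Theorem~\ref{t:main} and Corollary~\ref{c:rayleigh}. The proofs are in Section~\ref{s:proofs}, and Section~\ref{s:examples} discusses two examples.

\section{Preliminaries}
\label{s:prelim}

In this section and the next we set $\ep=1$ and write $\vp$ for a potential of period $\ell$. The upper half-plane is $\HH$, we write $z=\xi+iy$, and $\nabla^2$ is the Laplacian in $z$.

Let $\Phi(x;z)$ be the matrix solution of \eqref{e:zs} with $\Phi(0;z)=\I$. Put $M=\Phi(\ell;z)$ and $\Delta=\frac12\tr M$. For real $z$ we have $M\in SU(2)$. The zeros of $\Delta^2-1$ are the periodic and antiperiodic eigenvalues, and $\vp$ has \emph{simple spectrum} if all of them are simple. The Lax spectrum is $\Sigma=\{z:\Delta(z)\in[-1,1]\}$. It was shown in \cite{BOT} that
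\be
|y|\le\|\vp\|_\infty,\qquad |\xi y|\le\tfrac12\|\vp'\|_\infty\qquad(z\in\Sigma).
\label{e:bot}
\ee

We use the following result, rescaled to period $\ell$.

\begin{theorem}[Kappeler--Topalov, {\cite[Section 1]{KT}}]
\label{t:kt}
Potentials with simple spectrum are dense in every $H^k$. Each of them has a neighborhood $\mathcal W$ in $L^2$ with real analytic canonical coordinates $(\zeta_n)_{n\in\Z}\in\ell^2$, which restrict to real analytic coordinates on $\mathcal W\cap H^k$ with values in the corresponding weighted space. The set $\mathcal W$ is a union of tori $\{|\zeta_n|^2=I_n,\ n\in\Z\}$, and these are connected components of isospectral sets. There is one nonzero $I_n$ for each conjugate pair of simple eigenvalues, and all other eigenvalues are real and double. The NLS Hamiltonian is real analytic on $\mathcal W\cap H^1$ and depends only on the $I_n$. The flow is $\zeta_n\mapsto e^{-i\Omega_nt}\zeta_n$, where $\Omega$ is a constant multiple of the gradient of the Hamiltonian in $I$.
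\end{theorem}

We call such a torus \emph{regular} if its potentials are smooth, and \emph{finite-band} if only finitely many $I_n$ are nonzero. Finite-band tori are regular. The symbol $\E$ denotes the mean with respect to Haar measure on a torus. Setting $\zeta_n=0$ for $|n|>N$ approximates a regular torus by finite-band tori, in every $H^k$ and uniformly in the angles.

Next we recall the NLS hierarchy \cite{FT}. There is a unique traceless formal series
\be
S=\sigma_3+iQ\,z^{-1}+S_2z^{-2}+\cdots,\qquad S'=[-iz\sigma_3+Q,S],\qquad S^2=\I .
\label{e:S}
\ee
Its coefficients are Hermitian matrices of differential polynomials in $\vp,\bar\vp$. Let $V_a=(z^aS)_+$ for $a\ge0$, where $+$ denotes the polynomial part. The commuting vector fields $\partial_a$ of the hierarchy are those for which the equations
\be
\partial_av=-iV_av
\label{e:lax}
\ee
are compatible. They satisfy $\partial_aS=-i[V_a,S]$ and $\partial_aM=-i[V_a,M]$. Here $\partial_0\vp=-2i\vp$, $\partial_1=\partial_x$, and $2\partial_2$ is the NLS flow. Each $\partial_a$ has a Hamiltonian determined by $\Delta$, which is therefore constant on the tori. Hence $\partial_a$ is a constant vector field on each finite-band torus. In particular, on any regular torus the law of $\vp(x)$ is rotation invariant and independent of $x$. Differential polynomials are evaluated at $x=0$ unless stated otherwise.

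\section{Statistics on an isospectral torus}
\label{s:torus}

The Dirichlet eigenvalues are the zeros of $M_{11}-M_{12}+M_{21}-M_{22}$. The same combination of the entries of $S$ gives the series
\[
g=\tfrac12(S_{11}-S_{12}+S_{21}-S_{22})=1-i(\Re\vp)\,z^{-1}+\cdots .
\]
For $a\ge0$ define
\be
\rho_a=\frac{(z^ag)_+}{g}=z^a+\sum_{b\ge1}\kappa_{ab}z^{-b},\qquad
p_a=\E\rho_a=z^a+\sum_{b\ge1}\omega_{ab}z^{-b}.
\label{e:rho}
\ee
The $\kappa_{ab}$ are differential polynomials. They are the conserved densities ($a=1$) and their fluxes. To any array $c=(c_{ab})_{a\ge0,b\ge1}$ we attach a kernel and its Fredholm determinant on $L^2(0,s)$:
\be
K_c(r,r')=\sum_{a,b}c_{ab}\frac{r^a(-r')^{b-1}}{a!\,(b-1)!},\qquad
D_c(s)=\sum_{n\ge0}\frac{(-1)^n}{n!}\int_{[0,s]^n}\det\big(K_c(r_i,r_j)\big)\,dr .
\label{e:fredholm}
\ee
This is a formal power series in $s$. By the Cauchy--Binet formula, each of its coefficients is a finite linear combination of minors of $c$.

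\begin{theorem}
\label{t:exact}
On every regular torus the $\omega_{ab}$ are real, $\omega_{0b}=0$, and $b\,\omega_{ab}=a\,\omega_{ba}$ for $a,b\ge1$. Moreover, as power series in $s$,
\be
\E\,e^{-is\Re\vp(0)}=D_\omega(s).
\label{e:exact}
\ee
\end{theorem}

By rotation invariance, \eqref{e:exact} determines the law of $\vp(0)$. Its right side is a Sato tau function \cite{SW} for the span of the $p_a$. For the KdV equation, averages over finite-band tori were expressed through determinants of periods in \cite{FFM,BBS}.

The $p_a$ have a spectral meaning. On the surface $\mathcal X=\{(z,w):w^2=\Delta^2-1\ne0\}$, let $e$ be an eigenvector of $M$ with eigenvalue $\Delta+w$. The Lyapunov exponent of \eqref{e:lax} along $e$ is
\[
\Gamma_a(z,w)=\E\big[\Im(e^*V_ae)/|e|^2\big].
\]
For $z\in\HH\setminus\Sigma$, let $\gamma_a(z)$ be its value on the sheet where $|\Delta+w|>1$.

\begin{lemma}
\label{l:lyap}
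On a finite-band torus the following hold for $a\ge1$.

(i) $\Gamma_a$ is harmonic and odd in $w$, and $|\Gamma_a|\le C|y|(1+|z|)^{a-1}$ with $C$ depending on $a$ and the torus. It extends harmonically to the branch points.

(ii) $\gamma_1=\ell^{-1}\log|\Delta+w|$. For large $z\in\HH$ the series $p_a$ converges and $\gamma_a=\Im p_a$.

(iii) For every $c\in\R$, the function $|\gamma_a-c\gamma_1|$ extends to a continuous subharmonic function on $\HH$.
\end{lemma}

Torus averages are time averages for almost all data.

\begin{theorem}
\label{t:ergodic}
Let $\vp$ be a random smooth potential such that the real and imaginary parts of its Fourier coefficients are independent and have densities. Almost surely $\vp$ has simple spectrum, and the solution $\psi$ with datum $\vp$ is equidistributed on the torus through $\vp$. In particular, for all $x$ and all $F\in C(\C)$,
\[
\lim_{T\to\infty}\frac1T\int_0^TF(\psi(x,t))\,dt=\E F(\vp(0)),
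\]
where $\E$ is the mean over that torus.
\end{theorem}

\section{Statistics in the semiclassical limit}
\label{s:semi}

Fix a smooth $L$-periodic function $q:\R\to\C$, and put $A_-=\min|q|$ and $A_+=\max|q|$. On $\overline\HH$ let
\be
u(z)=\big\langle\Im\sqrt{z^2+|q|^2}\,\big\rangle ,
\label{e:u}
\ee
where the root has nonnegative imaginary part. This function is continuous and subharmonic. The measure $\nabla^2u$ is carried by the segment $i(0,A_+]$, which is the upper arm of the cross found in \cite{BOT}. In $\HH$, the function $u$ vanishes exactly on $i(0,A_-]$.

\begin{lemma}
\label{l:bvp}
For each $a\ge1$ there is a unique real continuous function $u_a$ on $\overline\HH\setminus\{iA_-\}$ such that $u_a-\Im z^a$ is bounded and tends to zero at infinity, and
\be
\nabla^2u_a=\frac{u_a}{u}\,\nabla^2u\quad\text{where }u>0,\qquad\quad u_a=0\quad\text{where }u=0 .
\label{e:bvp}
\ee
For $|z|>A_+$ one has $u_a=\Im\big(z^a+\sum_{b\ge1}\omega^q_{ab}z^{-b}\big)$, with real coefficients satisfying $|\omega^q_{ab}|\le2A_+^{a+b}$.
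\end{lemma}

The equation in \eqref{e:bvp} is meant in the sense of distributions. It is a differential form of the nonlinear dispersion relations of soliton gas theory \cite{ET,TW}. We set $\omega^q_{0b}=0$. The bound in the lemma makes $K_{\omega^q}$ entire, so $D_{\omega^q}$ is entire by Hadamard's inequality.

We first state a deterministic result, in the rescaled variable.

\begin{definition}
A sequence of smooth potentials $\vp_\ep$, $\ep\downarrow0$, with period $\ell=L/\ep$ and simple spectrum is \emph{admissible} if:

(A1) $\|\partial_x^k(\vp_\ep-q(\ep\,\cdot))\|_\infty\to0$ for every $k\ge0$;

(A2) for every $c\in(0,A_-)$ there is $r>0$ such that, for small $\ep$,
\be
|\Delta^2-1|+|\Delta'|\ge e^{-c\ell}\qquad\text{on }\ \{|\xi|\le r,\ c\le y\le A_-\}.
\label{e:nondeg}
\ee
\end{definition}

Condition (A2) excludes eigenvalues that are double up to an exponentially small error. It is void if $q$ has a zero.

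\begin{theorem}
\label{t:det}
There is a unique rotation invariant probability measure $P_q$ on $\C$ with
\be
\int e^{-is\Re\psi}\,dP_q(\psi)=D_{\omega^q}(s).
\label{e:Pq}
\ee
Along any admissible sequence, $\omega_{ab}\to\omega^q_{ab}$, and the law of $\vp(0)$ on the torus through $\vp_\ep$ converges to $P_q$ weakly and with all moments.
\end{theorem}

Now consider \eqref{e:nls} with the random datum
\be
\psi_\ep(x,0)=q(x)+r_\ep(x)+\delta_\ep\sqrt\ep\,\sum_{n\in\Z}\beta(\ep n)\,Z_n\,e^{2\pi inx/L}.
\label{e:data}
\ee
The $Z_n$ are independent standard complex Gaussians. The term $r_\ep$ is any smooth deterministic $L$-periodic perturbation with $\|(\ep\partial_x)^kr_\ep\|_\infty\to0$ for all $k$. The profile $\beta$ is continuous and decays faster than any power. We assume that, for some constant $m$,
\be
\beta(k)\ge e^{-m(1+|k|)^m},\qquad \delta_\ep\ge\ep^m,\qquad \delta_\ep\sqrt{\log(1/\ep)}\to0 .
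\label{e:noise}
\ee
So the noise has amplitude of order $\delta_\ep$ and varies on the scale of the instability. The Gaussian profile $\beta$ used in \cite{AZ,CE} is allowed.

\begin{lemma}
\label{l:noise}
Let $\vp_\ep(x)=\psi_\ep(\ep x,0)$. The norms in (A1) tend to zero in probability. For every $c\in(0,A_-)$ there is $r>0$ such that \eqref{e:nondeg} holds with probability tending to one.
\end{lemma}

\begin{theorem}
\label{t:main}
Let $\psi_\ep$ solve \eqref{e:nls} with the datum \eqref{e:data}, and let $F\in C(\C)$ have at most polynomial growth. Almost surely the time average below exists and does not depend on $x$. As $\ep\downarrow0$,
\be
\lim_{T\to\infty}\frac1T\int_0^TF(\psi_\ep(x,t))\,dt\ \longrightarrow\ \int F\,dP_q\qquad\text{in probability.}
\ee
\end{theorem}

The limit does not depend on the noise. It depends on $q$ only through the distribution of $|q|$.

\begin{corollary}[Rayleigh law]
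\label{c:rayleigh}
If $|q|\equiv A>0$, then $P_q$ has the density $(\pi A^2)^{-1}e^{-|\psi|^2/A^2}$. Hence, for all $x$ and $I>0$, the upper and lower densities of the set of times at which $|\psi_\ep(x,t)|^2>I$ both converge in probability to $e^{-I/A^2}$.
\end{corollary}

\begin{corollary}
\label{c:moments}
For every $q$,
\[
\int|\psi|^2dP_q=\langle|q|^2\rangle,\qquad
\int|\psi|^4dP_q=2\langle|q|^4\rangle,\qquad
\int|\psi|^6dP_q=2\langle|q|^6\rangle+32\,\omega^q_{33}.
\]
In particular the kurtosis doubles, and $P_q$ is Gaussian only if $|q|$ is constant.
\end{corollary}

\section{Proofs}
\label{s:proofs}

\subsection{Proofs: Statistics on an isospectral torus}

We begin with two auxiliary lemmas.

\begin{lemma}
\label{l:fb}
On a finite-band torus of dimension $N$ the following hold.

(a) For large $z$, uniformly on the torus, $S$ converges and equals $(M-\Delta)/w$ for one branch of $w=\sqrt{\Delta^2-1}$.

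(b) The fields $\partial_0,\dots,\partial_{N-1}$ span the tangent space.

(c) Let $z$ be large, let $v\neq0$ solve \eqref{e:lax} with $Sv=v$, and put $\lambda=(v_1+v_2)/\sqrt g$. Then
\be
\partial_a\log\lambda=-i\rho_a .
\label{e:lambda}
\ee
Consequently $\partial_a\rho_{a'}=\partial_{a'}\rho_a$, $\ p_0=1$, $\ \int_0^\ell\rho_1\,dx=\ell p_1$, and $\Delta+w=e^{-i\ell p_1}$.
\end{lemma}

\begin{proof}
(a) Outside a disc the zeros of $\Delta^2-1$ are real and double, and at them $M=\pm\I$ because $M\in SU(2)$. The number of simple zeros is even. So $(M-\Delta)/w$ is holomorphic and single valued outside the disc. The standard estimate $M=e^{-iz\ell\sigma_3}+o(e^{\ell|y|})$ shows that, for one choice of $w$, it tends to $\sigma_3$ on the circles $|z|=(n+\frac12)\pi/\ell$. By the maximum principle it is holomorphic at infinity. As a function of the base point it satisfies \eqref{e:S}, so its expansion is $S$.

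(b) Suppose that $\sum_{a\le n}c_a\partial_a\vp=0$ with $c_n=1$. Then $V=\sum c_aV_a$ is a periodic solution of $V'=-i[V_1,V]$, so it commutes with $M$. Thus $V=f\cdot(M-\Delta)$ with $f$ meromorphic. The polynomial $-\det V=f^2(\Delta^2-1)$ has degree $2n$, and it has odd order at each of the $2N$ simple eigenvalues. Hence $n\ge N$.

(c) In the coordinates $(v_1+v_2,\,v_1-v_2)$ the first row of $S$ is $(Y,g)$ for some $Y$. The relation $Sv=v$ gives $v_1-v_2=(v_1+v_2)(1-Y)/g$. Therefore
\[
\partial_a\log(v_1+v_2)=-i\big[(z^aY)_++\rho_a(1-Y)\big],\qquad
\partial_a\log g=-2i\big[(z^aY)_+-\rho_aY\big].
\]
This proves \eqref{e:lambda}, and compatibility of \eqref{e:lax} gives $\partial_a\rho_{a'}=\partial_{a'}\rho_a$. Along the periodic flow $\partial_0$ we have $v(t)=e^{-it\sigma_3}v(0)$, with $|v_2|<|v_1|$ and $g$ close to $1$. So $\rho_0$ has mean $1$. Finally, $\exp(-i\int_0^\ell\rho_1dx)$ is the Floquet multiplier $\Delta+w$. The integral is thus constant on the torus, and it equals its mean $\ell p_1$.
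\end{proof}

The second lemma is the classical link between the Gelfand--Levitan equation and Fredholm determinants \cite{Dy,SW}, written for formal series.

\begin{lemma}
\label{l:gl}
Let $c$ be any array, and put $\pi_a=z^a+\sum_bc_{ab}z^{-b}$. Let $f_j(s)$ be formal power series. Suppose that the coefficient of each power of $s$ in
$\Psi=e^{sz}\big(1+\sum_{j\ge1}f_j(s)z^{-j}\big)$
is a finite linear combination of the $\pi_a$. Then $(\log D_c)'=-f_1$.
\end{lemma}

\begin{proof}
Put $R(s,r)=\sum_jf_j(s)(s-r)^{j-1}/(j-1)!$. Then $\Psi_+=e^{sz}+\int_0^sR(s,r)e^{rz}dr$. A combination of the $\pi_a$ is recovered from its polynomial part by replacing $z^a$ with $\pi_a$. Hence
\[
\Psi=\Pi(s)+\int_0^sR(s,r)\Pi(r)\,dr,\qquad \Pi(r)=\sum_a\pi_a\,r^a/a! .
\]
Multiply by $e^{-r'z}$ and take the coefficient of $z^{-1}$. This gives
\[
R(s,r')=K_c(s,r')+\int_0^sR(s,r)K_c(r,r')\,dr .
\]
By iteration $f_1(s)=R(s,s)=\sum_{n\ge1}K_c^n(s,s)$, where powers are taken on $(0,s)$. On the other hand, $\log D_c=-\sum_n n^{-1}\tr K_c^n$ and $\partial_s\tr K_c^n=nK_c^n(s,s)$.
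\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:lyap}]
Let $\vp(t)$ be the flow of $\partial_a$, and let $v(t)$ solve \eqref{e:lax} with $v(0)=e$, chosen locally holomorphic in $z$. Then $v(t)$ is a holomorphic eigenvector for $\vp(t)$ with the same eigenvalue. By invariance of Haar measure,
\be
t\,\Gamma_a=\E\big[\log|v(t)|-\log|v(0)|\big].
\label{e:growth}
\ee
The quantity $\nabla^2\log|e|$ does not change when $e$ is multiplied by a nonvanishing holomorphic function. So it depends only on $(\vp,z,w)$, and invariance gives $\nabla^2\Gamma_a=0$.

Let $v_\pm$ be the solutions belonging to $\pm w$. Then $\det(v_+,v_-)$ is constant in $t$, while $|v_+||v_-|/|\det(v_+,v_-)|$ is a continuous function on the torus. So \eqref{e:growth} shows that $\Gamma_a$ is odd. The bound holds because $V_a$ is Hermitian for real $z$. A bounded harmonic function extends across a puncture, and this proves (i).

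Taking $t=\ell$ in \eqref{e:growth} gives the formula for $\gamma_1$. On the sheet of Lemma~\ref{l:fb}(a), the ratio $|\lambda|/|v|$ is a function on the torus, so \eqref{e:lambda} gives $\Gamma_a=\Im p_a$. This vanishes on $\R$, so the $\omega_{ab}$ are real. Hence $\Im p_1>0$ for large $z\in\HH$, and this is the sheet that defines $\gamma_a$. This proves (ii).

By oddness, $|\Gamma_a-c\Gamma_1|$ is a continuous function of $z$ alone. It is locally the modulus of a harmonic function, except at the branch points, where it vanishes. This proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:exact}]
All the assertions are relations among finitely many means of differential polynomials. By approximation we may assume that the torus is finite-band. We have already seen that $\omega$ is real and that $p_0=1$.

The vector field $\Gamma_a\nabla\Gamma_b-\Gamma_b\nabla\Gamma_a$ is single valued and divergence free on $\HH$ minus the branch points. It is bounded near these points and vanishes on $\R$. Its flux through a large half circle is therefore zero. By Lemma~\ref{l:lyap}(ii) this flux equals $\pi(a\omega_{ba}-b\omega_{ab})$.

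The span of the $\rho_a$ is $g^{-1}\C[z]$. So Lemma~\ref{l:gl} applies with $c=\kappa$ and $\Psi=e^{sz}/g$, where $f_1=i\Re\vp(0)$. Thus, for each single potential,
\[
e^{-is\Re\vp(0)}=D_\kappa(s).
\]
It remains to show that the mean of each minor of $\kappa$ is the same minor of $\omega$. We have $\partial_a\kappa_{a'b}=\partial_{a'}\kappa_{ab}$, and the constant fields $\partial_a$ span the tangent space. Fourier series on the torus then give smooth functions $\theta_b$ with
\[
\kappa_{ab}=\omega_{ab}+\partial_a\theta_b\qquad\text{for all }a .
\]
By the Laplace expansion, a minor of $\kappa$ differs from that of $\omega$ by a linear combination of Jacobians $\det(\partial_{a_i}\theta_{b_j})$. Each Jacobian is a divergence and has mean zero.
\end{proof}

Theorem~\ref{t:ergodic} rests on the next lemma. For KdV, nondegeneracy of the frequencies was derived from Abelian differentials by Krichever and by Bikbaev and Kuksin; see \cite{BK}.

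\begin{lemma}
\label{l:nonres}
Let $k\ne0$ be a finitely supported integer vector. Then $k\cdot\Omega$ does not vanish identically on any nonempty open subset of $\mathcal W\cap H^1$.
\end{lemma}

\begin{proof}
Suppose that it does. The open set contains a finite-band potential with $I_n>0$ whenever $k_n\ne0$. For small $s$ let $\mathcal T_s$ be the torus with actions $I+sk$. By symmetry of the Hessian of the Hamiltonian, $d\Omega_n/ds=\partial(k\cdot\Omega)/\partial I_n=0$ for every $n$. So the countable group $\mathcal M$ generated by the frequencies $\Omega_n/2$ of $\partial_2$ does not depend on $s$. The simple eigenvalues are constant in number and move continuously. Hence Lemma~\ref{l:fb} applies in a neighborhood of infinity that is independent of $s$.

\emph{Step 1.} Let $j$ be a large integer, and let $z$ be the large real solution of $p_1(z)=j\pi/\ell$. We claim that $2p_2(z)\in\mathcal M$.

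On $\mathcal T_s$ we have $M(z)=\pm\I$. Fix $\vp\in\mathcal T_s$, let $\vp(t)$ be its orbit under $\partial_2$, and let $U(t)\in SU(2)$ be the propagator of \eqref{e:lax}. Let $v(t)=U(t)v(0)$ be as in Lemma~\ref{l:fb}(c). The differential of $M$ with respect to the potential is
\be
dM[\dot\vp]=M\int_0^\ell\Phi^{-1}\dot Q\,\Phi\,dx .
\label{e:dM}
\ee
Concentrating $\dot\vp$ near $x=0$ shows that its range contains all off-diagonal anti-Hermitian matrices. These have no common eigenvector. By density there is $\dot\vp$, with finitely many nonzero coordinates $\dot\zeta_n$, such that $J=dM[\dot\vp]$ satisfies $\det(v(0),Jv(0))\ne0$.

Differentiate the identity $M(\vp(t))=U(t)M(\vp)U(t)^{-1}$ in the direction $\dot\vp$. Since $M=\pm\I$, the right side gives $J(t)=U(t)JU(t)^{-1}$. On the left, the linearized flow rotates each $\dot\zeta_n$ and adds a vector tangent to $\mathcal T_s$, which $dM$ annihilates. So $J(t)$ is a continuous function of finitely many phases $e^{-i\Omega_nt/2}$.

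The vector $v/\lambda$ is a continuous function on $\mathcal T_s$, and $\det(v(t),J(t)v(t))$ is a nonzero constant. Hence $\lambda(t)^{-2}$ is also a continuous function of these phases. It is bounded away from zero because $|v|$ is constant. The closure of the set of phases is a torus, on which a nonvanishing continuous function is a character times the exponential of a continuous function. By \eqref{e:lambda}, the time average of $2\rho_2(z)$ therefore lies in $\mathcal M$.

Time averages under a linear flow on a torus depend continuously on the initial point. As $\mathcal M$ is countable, this average is constant on $\mathcal T_s$, and so it equals $2p_2(z)$.

\emph{Step 2.} Near infinity write $p_2=F_s(p_1)$, where $F_s(p)-p^2$ is holomorphic at $p=\infty$. By Step 1 the continuous function $s\mapsto F_s(j\pi/\ell)$ takes countably many values, so it is constant. By the identity theorem $F_s=F$ does not depend on $s$.

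\emph{Step 3.} By Lemma~\ref{l:lyap}, the products $\partial_z\Gamma_a\,\partial_z\Gamma_b$ are single valued and meromorphic in $z$, and they equal $-p_a'p_b'/4$ near infinity. So they are rational. Hence
\[
f_s=p_2'/p_1'=F'(p_1)=2z+O(1/z),\qquad h_s=(f_s'/p_1')^2=F''(p_1)^2
\]
are rational functions of $z$. The image of $(f_s,h_s)$ is an irreducible algebraic curve containing the germ $(F',F''^2)$, so it does not depend on $s$. Let $\mathcal Y$ be its normalization and $\pi_s:\mathbb{CP}^1\to\mathcal Y$ the induced map.

The quadratic differential $df^2/h$ on $\mathcal Y$ pulls back to
\[
p_1'^2\,dz^2=\frac{\Delta'^2}{\ell^2(1-\Delta^2)}\,dz^2 ,
\]
which has a pole of order four at infinity and at most simple poles elsewhere. Since $f_s$ has a simple pole at infinity, $\pi_s$ is unramified there. So $df^2/h$ has a pole of order four at $\pi_s(\infty)$. Every preimage of this point is then a pole of order at least four, and the only preimage is $\infty$. Thus $\pi_s$ has degree one.

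It follows that $\pi_s^{-1}\circ\pi_0$ is a M\"obius map that fixes infinity and pulls $f_s$ back to $f_0$. By the expansion of $f_s$ it is the identity. Hence $p_1$ and $\Delta=\cos(\ell p_1)$ do not depend on $s$. The tori $\mathcal T_s$ then lie in one connected isospectral set, which contradicts Theorem~\ref{t:kt}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:ergodic}]
Let $f$ be real analytic on an open subset of $H^1$, and suppose that it vanishes on no nonempty open set. At every point some partial derivative of $f$ in the real Fourier coordinates is nonzero. So $\{f=0\}$ is covered by countably many sets $\{h=0,\ \partial_jh\ne0\}$, where $h$ is a derivative of $f$ and $\partial_j$ is a coordinate derivative. Such a set meets each line in the $j$th direction in a countable set. By Fubini's theorem, $\{f=0\}$ has probability zero.

Apply this first to the discriminant of the eigenvalues inside a circle, which is locally an analytic function of $\vp$. It vanishes on no open set, by the density statement in Theorem~\ref{t:kt}. So the spectrum is almost surely simple.

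Next cover the potentials with simple spectrum by countably many sets $\mathcal W$. In each of them apply the same argument to the functions $k\cdot\Omega$, using Lemma~\ref{l:nonres}. Almost surely the $\Omega_n$ are rationally independent, and the Kronecker--Weyl theorem gives equidistribution.
\end{proof}

\subsection{Proofs: Semiclassical limit}

\begin{proof}[Proof of Lemma~\ref{l:bvp}]
Let $h$ be the difference of two solutions. On the open set $\{h>0\}$ we have $u>0$ and $\nabla^2h=(h/u)\nabla^2u\ge0$. The function $h$ is bounded, and it tends to zero at infinity and at every boundary point of this set except possibly $iA_-$. One exceptional point does not affect the maximum principle for bounded functions, so the set is empty. Exchanging the two solutions gives uniqueness.

The same argument applies to $u_a-\Im z^a-A_+^a$. Indeed $|\Im z^a|\le A_+^a$ on $i[0,A_+]$, so $u_a>0$ at the points of this segment where that function is positive. Using both signs, we get $|u_a-\Im z^a|\le A_+^a$. Reflection in $\R$ gives the expansion and the bound on its coefficients.

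For existence, the next proof constructs a solution from any admissible sequence. Such sequences are produced in the proof of Theorem~\ref{t:main}, using only Theorem~\ref{t:ergodic} and Lemma~\ref{l:noise}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:det}]
Replace each $\vp_\ep$ by a finite-band truncation. Choose it so close that the first $1/\ep$ derivatives, the first $1/\ep$ moments and the $\omega_{ab}$ with $a,b\le1/\ep$ change by at most $\ep$. Require also that $\Delta^2$ and $\Delta'$ change by at most $e^{-\ell^2}$ on $|z|\le1/\ep$. Conditions (A1) and (A2) persist, and Lemma~\ref{l:lyap} now applies. Below, the constants $C$ do not depend on $\ep$, and $R=A_++2$.

\emph{Step 1: confinement of the spectrum.} For each $n$ there are numbers $\theta=\theta_\ep\to0$ such that every $z\in\Sigma\cap\HH$ satisfies
\be
y<d(\xi):=\theta(1+\xi^2)^{-n}\qquad\text{or}\qquad |\xi|<\theta,\ \ y<A_++\theta .
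\label{e:cusp}
\ee
To see this, let $v$ be a Floquet solution at $z$ with multiplier of modulus one. Let $H=V_{4n}(\xi)$, which is Hermitian. Compatibility of \eqref{e:lax} gives $H'+i[V_1(\xi),H]=i\partial_{4n}Q$. Since $v'=(-iV_1(\xi)+y\sigma_3)v$, we obtain
\[
(v^*Hv)'=v^*(i\partial_{4n}Q)v+2yH_{11}|v|^2 .
\]
The left side integrates to zero over a period. By (A1), $\partial_{4n}Q$ is bounded and $H_{11}=\xi^{4n}(1+O(1/\xi))$, uniformly in $\ep$. Hence $y\le C\xi^{-4n}$ for $|\xi|\ge C$. By \eqref{e:bot} we also have $y\le A_++o(1)$ and $|\xi|y\le\tau_\ep$, with $0<\tau_\ep\to0$. For $|\xi|\ge C$ take the geometric mean of the two decay bounds. Then \eqref{e:cusp} follows with $\theta=C\sqrt{\tau_\ep}+\|\vp_\ep-q(\ep\,\cdot)\|_\infty$.

\emph{Step 2: a uniform bound.} We claim that
\be
|\gamma_a(z)|\le Cy(1+|z|)^a\qquad\text{on }\HH .
\label{e:apriori}
\ee
Let $m_1$ be the best constant in this inequality, which is finite for each $\ep$ by Lemma~\ref{l:lyap}(i). Let $m_0$ be the supremum of $|\gamma_a|$ on $|z|\le R$. Take $n\ge a$.

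In the region $\{|z|>R,\ y>d(\xi)\}$, the function $\gamma_a-\Im z^a$ is harmonic and tends to zero at infinity. On the boundary its modulus is at most
\[
m_2=m_0+R^a+C\theta(1+m_1).
\]
So $|\gamma_a|\le|z|^a+m_2$ in this region. The same inequality holds in the rest of $\HH$, by the definitions of $m_0$ and $m_1$.

Now $|\gamma_a|$ is subharmonic and vanishes on $\R$. Harmonic measure in the half disc of radius $2R$ gives $m_0\le c_0((2R)^a+m_2)$ with an absolute constant $c_0<1$. Hence $m_2\le C(1+\theta m_1)$. Harmonic measure in half discs of radius $2$ centered on $\R$ gives $m_1\le C(1+m_2)$. Since $\theta\to0$, we conclude that $m_1\le C$.

Pass to a subsequence along which each $\gamma_a$ converges, locally uniformly on $\HH\setminus i(0,A_+]$, to a harmonic function $\tilde u_a$. It satisfies \eqref{e:apriori}, and $\tilde u_a-\Im z^a$ is bounded. By reflection, $\tilde u_a=\Im(z^a+\sum_b\tilde\omega_{ab}z^{-b})$ for $|z|>A_+$, with real coefficients.

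\emph{Step 3: convergence of the coefficients.} Take $n\ge a+b+2$ and $Y=\Im z^b$. Let $\chi$ be smooth, equal to $0$ on $(-\infty,\frac32]$ and to $1$ on $[2,\infty)$. Put
\[
\chi_1=\chi(|z|/R),\qquad \chi_2=\chi(y/d(\xi)),\qquad \chi_3=\chi(|z|/R'),
\]
where $R'=R'_\ep>2R$ is so large that $\gamma_a=\Im p_a$ for $|z|>R'$. Green's formula gives
\[
\int_\HH\gamma_a\nabla^2(\chi_3Y)=-\pi b\,\omega_{ab}.
\]
The function $\chi_2(\chi_1-\chi_3)Y$ has compact support in $\HH\setminus\Sigma$, so its Laplacian is orthogonal to $\gamma_a$. The function $(1-\chi_2)(\chi_1-\chi_3)Y$ is supported in the layer $y\le2d(\xi)$. There its Laplacian is $O((1+|\xi|)^b/d(\xi))$, while $\gamma_a=O((1+|\xi|)^ad(\xi))$. Integrating over the layer gives $O(\theta)$. Therefore
\[
\int_\HH\gamma_a\nabla^2(\chi_1Y)=-\pi b\,\omega_{ab}+O(\theta).
\]
This integral is over a fixed half annulus, and it tends to $-\pi b\,\tilde\omega_{ab}$ by bounded convergence. So $\omega_{ab}\to\tilde\omega_{ab}$.

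By Lemma~\ref{l:fb}(c), $\omega_{1b}$ is the mean over a period of the differential polynomial $\kappa_{1b}$ of $\vp_\ep$. By (A1), the terms containing derivatives disappear in the limit. For a constant potential $S=V_1/\sqrt{z^2+|\vp|^2}$, so $\rho_1=\sqrt{z^2+|\vp|^2}$. It follows that $\tilde u_1=u$.

\emph{Step 4: the region $u>0$.} By Lemma~\ref{l:lyap}(iii) and bounded convergence,
\be
\nabla^2|\tilde u_a-cu|\ge0\quad\text{in }\HH,\qquad\text{for every }c\in\R .
\label{e:sub}
\ee
Consider a disc on whose closure $u>0$. For large $c$, both $cu+\tilde u_a$ and $cu-\tilde u_a$ are positive there. So they agree almost everywhere with subharmonic functions. These are upper semicontinuous and have the continuous sum $2cu$, hence both are continuous. Thus $\tilde u_a$ extends continuously to $\{u>0\}$.

On any disc where $c<\tilde u_a/u<c'$, inequality \eqref{e:sub} now gives
$c\,\nabla^2u\le\nabla^2\tilde u_a\le c'\,\nabla^2u$.
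Shrinking the discs yields the equation in \eqref{e:bvp}.

\emph{Step 5: the segment $u=0$.} Here many branch points force a Dirichlet condition, much as many small holes do in homogenization \cite{CM}. Let $z_0\in i(0,A_-)$, and let $\mathcal D$ be a closed disc centered at $z_0$ and contained in the strip $0<y<A_-$. For small $c>0$ put
\[
\varrho=e^{-c\ell},\qquad G=\frac1{2\ell}\log|\Delta^2-1|,\qquad E=\{z\in\mathcal D:|\Delta^2-1|\le\varrho^4\}.
\]
We have $\sinh^2(\ell\gamma_1)\le|\Delta^2-1|\le\cosh^2(\ell\gamma_1)$. So $G\to u>0$ locally uniformly on $\mathcal D\setminus i\R$. For small $\ep$, the set $E$ therefore lies in the rectangle \eqref{e:nondeg}, at a fixed distance from its boundary.

We show that $|\gamma_a|\le C\varrho^{1/2}$ on $E$. Let $z\in E$, so that $|\Delta(z)\mp1|\le\varrho^4$ for one sign. In the rectangle, $|\Delta\mp1|<\varrho^3$ implies $|\Delta'|\ge\varrho/2$. Hence the local inverse of $\Delta$ at $z$ continues, along straight segments, to the whole disc of radius $\varrho^3$ about $\pm1$, and its values stay within $4\varrho^2$ of $z$. The equation $\Delta=\pm1+\tau^2$ then defines a coordinate disc $|\tau|<\varrho^{3/2}$ around a branch point. On it $\Gamma_a$ is harmonic and odd in $\tau$, and it is bounded by \eqref{e:apriori}. The point $z$ has $|\tau|\le\varrho^2$, which gives the claim.

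Fix $k>0$ and define
\[
F=\max\{|\gamma_a|-kG,\ 3kc\}\ \text{ on }\mathcal D\setminus E,\qquad F=3kc\ \text{ on }E .
\]
On the relative boundary of $E$ we have $-kG=2kc$. So for small $\ep$ the function $F$ equals $3kc$ near that boundary. Since $G$ is harmonic off $E$, the function $F$ is continuous and subharmonic. It is also bounded by $\sup_{\mathcal D}|\gamma_a|+3kc$.

Thus $F$ is dominated by its Poisson integral. Let $\ep\to0$ and then $c\to0$. We find that $\max\{|\tilde u_a|-ku,0\}$ is dominated on $\mathcal D\setminus i\R$ by its own Poisson integral. As $u(z_0)=0$,
\[
\limsup_{z\to z_0}|\tilde u_a(z)|\le\frac1{|\partial\mathcal D|}\int_{\partial\mathcal D}\max\{|\tilde u_a|-ku,\,0\}.
\]
The right side tends to zero as $k\to\infty$, because $u>0$ at all but two points of the circle. So $\tilde u_a$ extends continuously by zero to $i(0,A_-)$.

\emph{Step 6: conclusion.} We have shown that $\tilde u_a$ solves the problem of Lemma~\ref{l:bvp}. By uniqueness, $\omega_{ab}\to\omega_{ab}^q$ along the whole sequence. By Theorem~\ref{t:exact} the moments of $\Re\vp(0)$ converge, and the limits have the entire generating function $D_{\omega^q}$. The limiting moment problem is therefore determinate. A rotation invariant law is determined by the law of its real part, and the theorem follows.
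\end{proof}

\subsection{Proofs: Random initial data}

\begin{proof}[Proof of Lemma~\ref{l:noise}]
After division by $\delta_\ep$, the $H^k$ norm of the rescaled noise on a unit interval has Gaussian tails, uniformly in $\ep$. A union bound over $O(\ell)$ intervals shows that its $C^{k-1}$ norm is $O(\sqrt{\log\ell})$ with probability tending to one. With \eqref{e:noise}, this proves the first assertion.

For the second, we bound the probability that $\Delta(z)$ is close to $\pm1$ at a fixed point, and then compare areas. This device is borrowed from random matrix theory \cite{BKMS}. Write $\vp=\vp_\ep$ and $B=e^{\mu\ell}$, where $\mu>0$ is chosen at the end. In powers $B^C$ the exponent is an absolute constant, and all estimates are for sufficiently small $\ep$.

\emph{Step 1: upper bounds.} Take $z\in i[0,A_-]$ and a constant potential with modulus in $[A_-,A_+]$. Then $-iz\sigma_3+Q$ is traceless with nonnegative determinant, so its transfer matrices grow at most linearly. Hence there are $\Lambda$ and $r\in(0,c/2)$ with the following property. If $z$ is within $3r$ of the segment, and the potential is within $3r$ of such a constant on an interval of length at most $\Lambda$, then the transfer matrix over that interval has norm at most $e^{\mu\Lambda/2}$. We may assume $r<1/2$.

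The function $q(\ep\,\cdot)$ varies by $o(1)$ on such intervals. So if $\|\vp-q(\ep\,\cdot)\|_\infty\le2r$, all transfer matrices within $[0,\ell]$ are bounded by $B$ for $z$ in
\[
\mathcal R=\{|\xi|\le2r,\ c/2\le y\le A_-+r\}.
\]
By Duhamel's formula, $M$ and its first two derivatives in $z$ and in the $Z_n$ are then bounded by $B^4$.

Let $\alpha=1/(2m)$, where we may assume $m\ge1$. Call a mode \emph{low} if $|n|\le\ep^{-1-\alpha}$. By \eqref{e:noise}, the coefficient $\delta_\ep\sqrt\ep\,\beta(\ep n)$ of a low mode is at least $B^{-1}$. Let $X$ be the vector of real and imaginary parts of the low $Z_n$.

Put $\vartheta=\delta_\ep\ep^2$ and fix a large integer $k$, depending only on $m$. Let $\mathcal G$ be the event that
\begin{itemize}
\item $\|\vp-q(\ep\,\cdot)\|_\infty\le r$ and $\|\vp\|_{C^k}\le A_++1$;
\item all $|X_i|\le\ell$;
\item $|(|\vp|^2)'(j)|\ge\vartheta$ at every integer $j\in[1,\ell-1]$.
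\end{itemize}
The first condition implies $|\vp|\ge A_-/2$. Given $\vp(j)$, the derivative $\vp'(j)$ is a shifted circular Gaussian whose variance is at least a constant times $\delta_\ep^2$. So the probability that the first condition holds and the third fails is $O(\ell\vartheta/\delta_\ep)=O(\ep)$. Hence $\operatorname{Prob}(\mathcal G)\to1$.

\emph{Step 2: $X\mapsto M(z)$ is a submersion.} Assume $\mathcal G$ and $z\in\mathcal R$. Let $J$ be a traceless matrix of norm one, and put
\[
W=\Phi J\Phi^{-1}=\begin{pmatrix}W_1&W_2\\W_3&-W_1\end{pmatrix},\qquad G=W_3-\overline{W_2}.
\]
By \eqref{e:dM},
\be
\Re\tr\big(JM^{-1}dM[\dot\vp]\big)=\Re\int_0^\ell G\dot\vp\,dx .
\label{e:grad}
\ee
The entries of $W$ satisfy
\[
W_1'=\vp W_3+\bar\vp W_2,\qquad W_2'=-2izW_2-2\vp W_1,\qquad W_3'=2izW_3-2\bar\vp W_1 .
\]
With $h=\Im W_1$ and $G_1=y\overline{W_2}+ih\bar\vp$, these equations give
\begin{gather*}
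h'=\Im(\vp G),\qquad 4G_1=2izG-G',\\
G_1'-2i\bar zG_1-ih'\bar\vp=2\bar\vp\,(\xi h-y\Re W_1)+ih\bar\vp' .
\end{gather*}
The left side of the last identity is $O(N)$, where $N=|G|+|G'|+|G''|$. Multiply that identity by $\vp$. Its imaginary part gives $h\,(|\vp|^2)'=O(N)$. Its real part then bounds $\Re W_1$, because $y\ge c/2$. Finally $G_1$ and $G$ bound $W_2$ and $W_3$. Thus
\[
|W(j)|\le CN(j)/\vartheta\qquad\text{for all integers }j\in[1,\ell-1].
\]

Let $W_*=\max_{[0,\ell]}|W|\ge1$, and choose $j$ with $|W(j)|\ge W_*/C$. The differential equations give $\|G\|_{C^k}\le CW_*$. On $[j-\frac12,j+\frac12]$, the interpolation inequality
$\|G\|_{C^2}\le C\|G\|_{L^2}^{2/7}\|G\|_{C^3}^{5/7}$
then yields $\|G\|_{L^2}\ge\vartheta^4W_*/C$.

Let $\chi\ge0$ be a smooth cutoff, equal to one on this interval and supported in $(j-1,j+1)$. For $\dot\vp=\chi\overline G$, the expression \eqref{e:grad} is at least $\vartheta^8W_*^2/C$. The modes of $\dot\vp$ that are not low have $L^2$ norm at most $C\ep^{\alpha k}W_*$, so they contribute at most $C\sqrt\ell\,\ep^{\alpha k}W_*^2$. This is negligible for large $k$, since $\vartheta\ge\ep^{m+2}$. The low modes of $\dot\vp$ correspond to a vector $\dot X$ of length at most $CBW_*$.

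As $J$ was arbitrary, the real linear map $\dot X\mapsto M^{-1}dM$ is onto $\mathfrak{sl}_2(\C)$, and its six singular values are at least $B^{-2}$.

\emph{Step 3: a small ball estimate.} By the Cauchy--Binet formula, at each point of $\mathcal G$ some six coordinates of $X$ give a Jacobian of size at least $B^{-C}$ with respect to Haar measure on $SL_2(\C)$. There are at most $B$ choices of six coordinates. Fix one choice and condition on all the other Gaussians.

By Step 1, around each such point the map to $SL_2(\C)$ is injective on a ball of radius $B^{-C}$, with Jacobian at least $B^{-C}$. At most $B^C$ of these balls cover all such points in $[-\ell,\ell]^6$. The Gaussian density is bounded. So for every Borel set $\mathcal Z$,
\[
\operatorname{Prob}\{\mathcal G,\ M(z)\in\mathcal Z\}\le B^C\operatorname{Haar}(\mathcal Z).
\]
In the coordinates $(M_{11},M_{22},M_{12})$, Haar measure has density $|M_{12}|^{-2}$. If $|M|\le B$, then $|M_{11}M_{22}-1|/B\le|M_{12}|\le B$. Integration in $M_{12}$ leaves $2\pi\log^+(B^2/|M_{11}M_{22}-1|)$. At fixed trace, the integral of this over $|M_{11}|\le B$ is at most $B^C$. Hence
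\be
\operatorname{Prob}\{\mathcal G,\ |\Delta(z)\mp1|\le\tau\}\le B^C\tau^2\qquad(z\in\mathcal R,\ \tau>0).
\label{e:ball}
\ee

\emph{Step 4: comparison of areas.} Let $\varrho=e^{-c\ell}$. Suppose that $\mathcal G$ holds and \eqref{e:nondeg} fails at $z_1$. Then $|\Delta'(z_1)|<\varrho$, and $|\Delta(z_1)\mp1|<\varrho$ for one sign. By Taylor's formula, $|\Delta\mp1|\le B^5\varrho$ on the disc of radius $\sqrt\varrho$ about $z_1$. This disc lies in $\mathcal R$ and has area $\pi\varrho$.

On the other hand, \eqref{e:ball} shows that on $\mathcal G$ the expected area of $\{z\in\mathcal R:|\Delta\mp1|\le B^5\varrho\}$ is at most $B^C\varrho^2$. By Markov's inequality, failure on $\mathcal G$ has probability at most $B^C\varrho$. This tends to zero once $\mu<c/C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
By Theorem~\ref{t:ergodic}, almost surely $\vp_\ep$ has simple spectrum and the time average equals the mean over its torus. Take any sequence $\ep\downarrow0$. It suffices to check (A2) for $c=1/j$ with $j$ a large integer. So by Lemma~\ref{l:noise}, the Borel--Cantelli lemma and a diagonal argument, some subsequence is almost surely admissible. Along it the averages converge almost surely, by Theorem~\ref{t:det}. This implies convergence in probability.
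\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:rayleigh}]
Let $p(z)=\sqrt{z^2+A^2}=z+A^2/(2z)+\cdots$, so that $u=\Im p$. Let $F_a$ be the real polynomial with $F_a(p(z))=z^a+O(1/z)$. The function $\Im F_a(p)$ is harmonic where $u>0$ and vanishes where $u=0$. So it equals $u_a$. The series attached to the array $\omega^q$ are therefore the $F_a(p)$, with $F_0=1$, and they span $\C[p]$.

Lemma~\ref{l:gl} now applies to
\[
\Psi=e^{sp(z)}=e^{sz}\big(1+sA^2/(2z)+\cdots\big).
\]
It gives $D_{\omega^q}(s)=e^{-A^2s^2/4}$, which identifies $P_q$. The statement about densities of times follows by bounding the indicator of $\{|\psi|^2>I\}$ above and below by continuous functions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:moments}]
Write $\omega=\omega^q$. For even $a$, the function $\Im z^a$ vanishes on both axes, so it equals $u_a$. For odd $a$, uniqueness gives $u_a(-\bar z)=u_a(z)$. Hence $\omega_{ab}=0$ unless $a$ and $b$ are both odd. Minors of order two then first contribute to $D_\omega$ at order $s^8$.

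The symmetry $b\,\omega_{ab}=a\,\omega_{ba}$ passes to the limit. So \eqref{e:fredholm} shows that the second, fourth and sixth moments of $\Re\psi$ are
\[
\omega_{11},\qquad -3\omega_{13}-\omega_{31}=-6\omega_{13},\qquad
5\omega_{15}+10\omega_{33}+\omega_{51}=10(\omega_{15}+\omega_{33}).
\]
Since $u_1=u$,
\be
\omega_{11}=\tfrac12\langle|q|^2\rangle,\qquad\omega_{13}=-\tfrac18\langle|q|^4\rangle,\qquad\omega_{15}=\tfrac1{16}\langle|q|^6\rangle .
\label{e:row}
\ee
By rotation invariance, the corresponding moments of $|\psi|$ are larger by the factors $2$, $8/3$ and $16/5$. Finally, a circular Gaussian has $\E|\psi|^4=2(\E|\psi|^2)^2$, which forces $\langle|q|^4\rangle=\langle|q|^2\rangle^2$.
\end{proof}

\section{Examples}
\label{s:examples}

\subsection{The plane wave with and without noise}

On any regular torus, Theorem~\ref{t:exact} gives $\E(\Re\vp)^4=3\omega_{22}-6\omega_{13}$. For the unperturbed plane wave, averaging \eqref{e:rho} over the phase gives
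\[
p_1=\sqrt{z^2+A^2},\qquad p_2=z\sqrt{z^2+A^2}-A^2/2 .
\]
So $\omega_{13}=\omega_{22}=-A^4/8$, and the formula returns $3A^4/8$, the correct value for $|\psi|\equiv A$. Noise leaves $p_1$ unchanged in the limit. It splits the double eigenvalues on $i(0,A)$, however, and this replaces $p_2$ by $z^2$. The fourth moment of $\Re\psi$ becomes $3A^4/4$. Thus the limiting values of the conserved densities do not determine the statistics, and the noise in Theorem~\ref{t:main} cannot be omitted.

\subsection{Trains of narrow pulses}

Let $q_0\not\equiv0$ be smooth and supported in $(0,L)$. For small $\alpha>0$, let $q$ be the $L$-periodic extension of $q_0(x/\alpha)$ from $[0,L]$. Then $A_-=0$ and $u(iy)\ge(1-\alpha)y$. Regard $\nu=\nabla^2u$ as a measure on $(0,A_+]$, and put
\[
G(z,\eta)=\frac1{2\pi}\log\Big|\frac{z+i\eta}{z-i\eta}\Big| .
\]
Then $u=\Im z-\int G\,d\nu$, so $\int G(iy,\eta)\,d\nu(\eta)\le\alpha y$. Consider the equation
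\[
f(y)=y^2+\frac1y\int G(iy,\eta)\big(f(y)-f(\eta)\big)\,d\nu(\eta),\qquad 0<y\le A_+ .
\]
The integral operator has norm at most $2\alpha$ on bounded functions, so there is a solution $f=y^2+O(\alpha)$.

The function $\Im z^3+\int Gf\,d\nu$ is continuous, because $f$ is bounded and $\int G\,d\nu$ is continuous. It equals $-fu$ on $i(0,A_+]$, and its Laplacian is $-f\nu$. By Lemma~\ref{l:bvp} it is $u_3$. Expanding $G$ at infinity gives
\[
\omega^q_{13}=-\frac1{3\pi}\int\eta^3d\nu,\qquad
\omega^q_{15}=\frac1{5\pi}\int\eta^5d\nu,\qquad
\omega^q_{33}=\frac1{3\pi}\int\eta^3f\,d\nu .
\]
The means $\langle|q|^{2n}\rangle$ are proportional to $\alpha$. So \eqref{e:row} gives $\omega^q_{33}=\frac5{48}\langle|q|^6\rangle+O(\alpha^2)$, and Corollary~\ref{c:moments} yields
\be
\int|\psi|^6\,dP_q=\Big(\frac{16}3+O(\alpha)\Big)\langle|q|^6\rangle .
\ee
Formula \eqref{e:mixture} predicts the factor $6$. The mixture of Rayleigh laws is therefore not the exact infinite-time law, although it has the correct second and fourth moments.

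Since (A2) is void for this $q$, a diagonal argument in Theorem~\ref{t:det} shows that $\omega^q$ varies continuously under small smooth perturbations of $q$. The same discrepancy therefore occurs for some strictly positive single-lobe potentials, a class considered in \cite{BOT,CE}.

\begin{thebibliography}{99}
\small
\bibitem{ARS} D.S. Agafontsev, S. Randoux and P. Suret, ``Extreme rogue wave generation from narrowband partially coherent waves'', Phys. Rev. E \textbf{103}, 032209 (2021)
\bibitem{AZ} D.S. Agafontsev and V.E. Zakharov, ``Integrable turbulence and formation of rogue waves'', Nonlinearity \textbf{28}, 2791--2821 (2015)
\bibitem{BBS} O. Babelon, D. Bernard and F.A. Smirnov, ``Null-vectors in integrable field theory'', Commun. Math. Phys. \textbf{186}, 601--648 (1997)
\bibitem{BKMS} J. Banks, A. Kulkarni, S. Mukherjee and N. Srivastava, ``Gaussian regularization of the pseudospectrum and Davies' conjecture'', Commun. Pure Appl. Math. \textbf{74}, 2114--2131 (2021)
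\bibitem{BK} R.F. Bikbaev and S.B. Kuksin, ``On the parametrization of finite-gap solutions by frequency and wavenumber vectors and a theorem of I. Krichever'', Lett. Math. Phys. \textbf{28}, 115--122 (1993)
\bibitem{BOT} G. Biondini, J. Oregero and A. Tovbis, ``On the spectrum of the periodic focusing Zakharov--Shabat operator'', arXiv:2010.04263
\bibitem{CM} D. Cioranescu and F. Murat, ``A strange term coming from nowhere'', in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, 1997
\bibitem{CE} T. Congy and G.A. El, ``Soliton gas resolution and statistics of random wave fields in semiclassical integrable turbulence'', arXiv:2605.06306
\bibitem{C+} T. Congy, G.A. El, G. Roberti, A. Tovbis, S. Randoux and P. Suret, ``Statistics of extreme events in integrable turbulence'', Phys. Rev. Lett. \textbf{132}, 207201 (2024)
\bibitem{D+} G. Del Vecchio Del Vecchio, A. Bastianello, A. De Luca and G. Mussardo, ``Exact out-of-equilibrium steady states in the semiclassical limit of the interacting Bose gas'', arXiv:2002.01423
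\bibitem{Dy} F.J. Dyson, ``Fredholm determinants and inverse scattering problems'', Commun. Math. Phys. \textbf{47}, 171--183 (1976)
\bibitem{ET} G.A. El and A. Tovbis, ``Spectral theory of soliton and breather gases for the focusing nonlinear Schr\"odinger equation'', Phys. Rev. E \textbf{101}, 052207 (2020)
\bibitem{FT} L.D. Faddeev and L.A. Takhtajan, ``Hamiltonian methods in the theory of solitons'', Springer, 1987
\bibitem{FFM} H. Flaschka, M.G. Forest and D.W. McLaughlin, ``Multiphase averaging and the inverse spectral solution of the Korteweg--de Vries equation'', Commun. Pure Appl. Math. \textbf{33}, 739--784 (1980)
\bibitem{G+} A. Gelash, D. Agafontsev, V. Zakharov, G. El, S. Randoux and P. Suret, ``Bound state soliton gas dynamics underlying the spontaneous modulational instability'', Phys. Rev. Lett. \textbf{123}, 234102 (2019)
\bibitem{GGMN} M. Girotti, T. Grava, K.D.T-R. McLaughlin and J. Najnudel, ``Law of large numbers and central limit theorem for random sets of solitons of the focusing nonlinear Schr\"odinger equation'', arXiv:2411.17036
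\bibitem{KT} T. Kappeler and P. Topalov, ``Arnold--Liouville theorem for integrable PDEs: a case study of the focusing NLS equation'', arXiv:2002.11638
\bibitem{SW} G. Segal and G. Wilson, ``Loop groups and equations of KdV type'', Publ. Math. IH\'ES \textbf{61}, 5--65 (1985)
\bibitem{TW} A. Tovbis and F. Wang, ``Recent developments in spectral theory of the focusing NLS soliton and breather gases: the thermodynamic limit of average densities, fluxes and certain meromorphic differentials; periodic gases'', arXiv:2203.03566
\bibitem{Z} V.E. Zakharov, ``Turbulence in integrable systems'', Stud. Appl. Math. \textbf{122}, 219--234 (2009)
\bibitem{ZS} V.E. Zakharov and A.B. Shabat, ``Exact theory of two-dimensional self-focusing and one-dimensional self-modulation of waves in nonlinear media'', Sov. Phys. JETP \textbf{34}, 62 (1972)
\end{thebibliography}
\end{document}
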